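\documentclass[11pt]{amsart}

\usepackage{fullpage, amsmath, amsthm, amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\GD}{\Gamma_p^{*}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{On the Rohrlich--Lang conjecture for Diamond's $p$-adic gamma function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1977, Diamond used Stirling's series to define a $p$-adic log gamma function outside $\Z_p$. Its exponential satisfies translation, reflection and multiplication formulas, and the analog of the Rohrlich--Lang conjecture asks for all algebraic relations among its values at rational points. We settle this problem for every odd prime $p$ when the denominators are powers of $p$: the three formulas account for every relation. In particular, each of these values is transcendental. We deduce the algebraic independence of a family of $p$-adically convergent hypergeometric sums.
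\end{abstract}

\maketitle

\section{Introduction}

In 1977, Diamond \cite{Diamond} introduced the function
\begin{equation}\label{stirling}
G_p(x)=\left(x-\frac12\right)\log_p x-x+\sum_{k=1}^{\infty}\frac{B_{2k}}{2k(2k-1)x^{2k-1}},\qquad x\in\Q_p\setminus\Z_p,
\end{equation}
where $\log_p$ is the logarithm with $\log_p p=0$. This is Stirling's series. It diverges at every complex number, but it converges $p$-adically for $|x|_p>1$. Table \ref{table} compares the functional equations of $G_p$ with those of $\gamma(x)=\Gamma(x)/\sqrt{2\pi}$.

\begin{table}[h]
\caption{The standard relations}\label{table}
\small
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{lll}
 & {\bf Complex} & {\bf $p$-adic}\\
(T) & $\gamma(x+1)=x\gamma(x)$ & $G_p(x+1)=G_p(x)+\log_p x$\\
(R) & $\gamma(x)\gamma(1-x)=1/(2\sin\pi x)$ & $G_p(x)+G_p(1-x)=0$\\
(M) & $\prod_{j=0}^{m-1}\gamma\big(\frac{x+j}{m}\big)=m^{\frac12-x}\gamma(x)$ & $\sum_{j=0}^{m-1}G_p\big(\frac{x+j}{m}\big)=G_p(x)+\big(\frac12-x\big)\log_p m$
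\end{tabular}
\end{table}

Rohrlich conjectured that the complex relations explain every multiplicative dependence, modulo algebraic numbers, among gamma values at rational points. Lang \cite{Lang} extended the conjecture to polynomial relations. Chudnovsky \cite{Chudnovsky} proved it for the denominators $3$, $4$ and $6$, and Anderson, Brownawell and Papanikolas \cite{ABP} proved its analog over function fields. A proof of the full complex conjecture has recently been announced; see \cite{Xiang}, which draws on a formal development by OpenAI and also credits work of Goel. We do not use these results.

Less is known at finite places. For Morita's gamma function, which is defined on $\Z_p$, the formula of Gross and Koblitz \cite{GrossKoblitz} produces algebraic values. Coleman \cite{Coleman} expressed the Frobenius matrices of Fermat curves through $p$-adic gamma values, and Kashio \cite{Kashio} put the case of bad reduction in terms of $G_p$. The transcendence of crystalline periods of this kind is the subject of questions of Andr\'e \cite{Andre} and of conjectures of Ancona and Fr\u{a}\c{t}il\u{a} \cite{AnconaFratila}. Wei \cite{Wei} formulates a related conjecture over function fields. There are transcendence results for the first derivative of $G_p$ \cite{ChatterjeeGun} and irrationality results for higher derivatives \cite{Calegari, Beukers}. We have found no published proof that even one value of the gamma function attached to $G_p$ at a rational point is transcendental.

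Throughout, $p$ is an odd prime, and we fix an embedding of $\Qb$ in $\Qb_p$. For $x\in\Q_p\setminus\Z_p$, choose $\GD(x)\in\Qb_p^{\times}$ with
\[
\log_p\GD(x)=G_p(x).
\]
Two choices differ by a root of unity times a rational power of $p$, so the choice does not affect algebraic independence. Our main result is the following.

\begin{theorem}\label{main}
Let $p$ be an odd prime, and let $N=p^n$ with $n\ge1$. Then the $\varphi(N)/2$ numbers
\[
\GD\left(\frac aN\right),\qquad 0<a<\frac N2,\quad p\nmid a,
\]
are algebraically independent over $\Q$.
\end{theorem}

The relations of Table \ref{table} write every $\GD(x)$ with $x\in\frac1N\Z\setminus\Z$ as an algebraic multiple of a Laurent monomial in these numbers (see Section \ref{diamond}). Theorem \ref{main} therefore gives the Rohrlich--Lang conjecture for $\GD$ on $\Z[1/p]$.

\begin{corollary}\label{RL}
For $x\in\Z[1/p]\setminus\Z$, the number $\GD(x)$ is transcendental. All polynomial relations over $\Qb$ among these numbers follow from {\rm (T)}, {\rm (R)} and {\rm (M)}.
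\end{corollary}

The theorem can also be stated for explicit series of rational numbers. Write $(x)_k=x(x+1)\cdots(x+k-1)$.

\begin{theorem}\label{sums}
Let $p$ be an odd prime, and let $N=p^n$ with $n\ge1$. Then the series
\[
\sum_{k=0}^{\infty}\frac{(\frac12)_k^2}{k!\,(1+\frac aN)_k},\qquad 0<a<\frac N2,\quad p\nmid a,
\]
converge in $\Q_p$ to algebraically independent numbers.
\end{theorem}

For instance, $\sum_k(\frac12)_k^2/(k!(\frac43)_k)$ is a transcendental element of $\Q_3$. We also obtain a statement about the Kubota--Leopoldt $L$-function, in which $\omega$ is the Teichm\"uller character.

\begin{corollary}\label{Lcor}
Let $\chi$ be an odd Dirichlet character whose conductor is a power of $p$. Then $\sum_{\chi'}L_p'(0,\chi'\omega)$, where $\chi'$ runs over the conjugates of $\chi$ over $\Q$, is not the $p$-adic logarithm of an algebraic number. In particular, it is nonzero.
\end{corollary}

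To prove Theorem \ref{main}, we compare two abelian varieties with complex multiplication (CM) by $\Q(\zeta_N)$ whose CM types differ in a single place. Their reductions are isogenous, and a multiple of the isogeny lifts to an analytic map between their universal vector extensions. This map is linear in all but one of the vector directions. As a result, a certain matrix of Taylor coefficients is extremely close to a matrix of small rank. The use of universal extensions for algebraic independence goes back to Chudnovsky's work with quasi-periodic functions \cite{Chudnovsky}. Such pairs of CM types appear, for another purpose, in the work of Yuan and Zhang \cite{YuanZhang}.

Section \ref{preliminaries} contains a counting lemma and background material. In Section \ref{lower} we bound the transcendence degree of the matrix of such an isogeny from below. In Section \ref{proofmain} we relate this matrix to $\GD$ and prove Theorem \ref{main}, and Section \ref{proofsums} treats the applications. We do not settle the case $p=2$ or the case of denominators with a second prime factor. A conjecture for the latter is stated in Section \ref{conjectures}.

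\section{Preliminaries}\label{preliminaries}

We write $|\cdot|$ for the absolute value on $\C_p$, and also for the maximum norm on vectors and matrices. For nonzero $x,y\in\Qb_p$, the notation $x\sim y$ means that $x/y\in\Qb$.

Let $k\subset\Qb$ be a number field. The \emph{length} of a polynomial over $k$ is the sum, over its coefficients, of the largest complex absolute value of a conjugate of the coefficient. A polynomial has \emph{size at most} $\delta$ if its degree is at most $\delta$ and its length is at most $e^{\delta}$.

The following lemma extracts a small polynomial from a matrix which is close to one of low rank. Unlike a minor, this polynomial is hardly larger than the entries. It serves the purpose for which Laurent and Roy \cite{LaurentRoy} use criteria with multiplicities.

\begin{lemma}\label{counting}
Let $\delta\ge2$, and let $\cQ$ be a matrix with $m$ columns, $1\le m\le e^{\delta}$, whose entries lie in $\cO_k[X_1,\ldots,X_q]$ and have size at most $\delta$. Let $\theta\in\C_p^q$ with $|\theta|\le1$. Suppose that $\cQ(\theta)$ has rank $m$ and lies within $\varepsilon$ of a matrix of rank at most $m/2$. Then there is $P\in\cO_k[X_1,\ldots,X_q]$ of size at most $C\delta\log\delta$ such that
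\[
0<|P(\theta)|\le\varepsilon,
\]
where $C$ depends only on $k$ and $q$.
\end{lemma}

\begin{proof}
The columns of $\cQ(\theta)$ lie within $\varepsilon$ of a subspace $U$ of dimension $r\le m/2$. Choose a set $I$ of $r$ coordinates giving a Pl\"ucker coordinate of $U$ of largest absolute value. By Cramer's rule, the norm of any vector of $U$ is attained on $I$. Hence
\begin{equation}\label{smallvector}
|x|\le1\ \text{ and }\ (\cQ(\theta)x)_i=0\ \text{ for all } i\in I\qquad\Longrightarrow\qquad|\cQ(\theta)x|\le\varepsilon .
\end{equation}

For $j\ge0$, let $\cB_j$ be the set of values at $\theta$ of the polynomials over $\cO_k$ of degree at most $j\delta$ and length at most $e^{2j\delta}$. We have $\#\cB_0\ge2$, and $\log\#\cB_j\ll(j\delta)^{q+1}$ for $j\ge1$. If $\#\cB_{j+1}\ge(\#\cB_j)^2$ for all $j<J$, then $\#\cB_J\ge2^{2^J}$. It follows that $\#\cB_{j+1}<(\#\cB_j)^2$ for some $j\ll\log\delta$.

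Fix this $j$. For $x\in\cB_j^m$, the coordinates of $\cQ(\theta)x$ lie in $\cB_{j+1}$. Since $(\#\cB_{j+1})^r<(\#\cB_j)^m$, there are distinct $x,x'\in\cB_j^m$ whose images agree on $I$. The vector $\cQ(\theta)(x-x')$ is nonzero because $\cQ(\theta)$ has rank $m$, and its norm is at most $\varepsilon$ by \eqref{smallvector}. Any nonzero coordinate of it is a difference of two elements of $\cB_{j+1}$, and this gives $P$.
\end{proof}

\subsection{Diamond's gamma function}\label{diamond}

The $p$-adic relations of Table \ref{table} are proved in \cite{Diamond}; see also \cite[\S11.5]{Cohen}. For rational $x\notin\Z_p$ they give
\begin{equation}\label{relations}
\GD(x+1)\sim\GD(x),\qquad\GD(x)\GD(1-x)\sim1,\qquad\prod_{j=0}^{m-1}\GD\left(\frac{x+j}m\right)\sim\GD(x).
\end{equation}
Taking $m$ to be a power of $p$ expresses each value on $\frac1N\Z\setminus\Z$ through values of exact denominator $N$. The first two relations reduce these to the values in Theorem \ref{main}. This justifies Corollary \ref{RL}.

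In the same way, the numbers of Theorem \ref{main} for $N$ are, up to algebraic factors, nonconstant Laurent monomials in pairwise disjoint sets of the numbers for $pN$. It is therefore enough to prove the theorem for large $n$.

\subsection{Universal extensions and crystalline cohomology}\label{crystal}

Let $A$ be an abelian variety of dimension $g$ over $\Qb$. Its universal vector extension is an exact sequence
\[
0\longrightarrow V_A\longrightarrow A^{\natural}\longrightarrow A\longrightarrow0,
\]
in which $V_A$ is a vector group of dimension $g$, and $\Hom(A^{\natural},\mathbb G_a)=0$. The space $\Lie A^{\natural}$ is dual to $H^1_{\rm dR}(A)$, and $V_A$ is the annihilator of the holomorphic forms \cite{MazurMessing}.

Suppose that $A$ has good reduction $A_0$ over $\overline{\mathbb F}_p$ at our fixed place. The isomorphism of Berthelot and Ogus \cite{BerthelotOgus} reads
\begin{equation}\label{BO}
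H^1_{\rm dR}(A)\otimes_{\Qb}\Qb_p\cong H^1_{\rm cris}(A_0)\otimes_{\Q_p^{\rm nr}}\Qb_p,
\end{equation}
where crystalline cohomology is taken with coefficients in the maximal unramified extension $\Q_p^{\rm nr}$. If $B$ is a second such variety, a homomorphism $f\colon A_0\to B_0$ thus induces a map $f^*$ on de Rham cohomology over $\Qb_p$. We write
\[
f_*\colon\Lie A^{\natural}\otimes\Qb_p\longrightarrow\Lie B^{\natural}\otimes\Qb_p
\]
for its transpose. The universal extension is itself a crystal, which we use in the following form.

\begin{theorem}[Messing \cite{Messing}, Mazur and Messing {\cite[Chapter II]{MazurMessing}}]\label{messing}
Let $R$ be the ring of integers of a sufficiently large finite extension of $\Q_p$. Let $\widehat A^{\natural}$ and $\widehat B^{\natural}$ be the $p$-adic completions of the universal extensions of the abelian schemes over $R$ which extend $A$ and $B$. After replacing $f$ by a positive integer multiple, there is a homomorphism of formal group schemes
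\[
\psi\colon\widehat A^{\natural}\longrightarrow\widehat B^{\natural}
\]
whose differential is $f_*$ and whose special fiber is the map $A_0^{\natural}\to B_0^{\natural}$ induced by $f$.
\end{theorem}

The multiple is needed to lift $f$ to $R/pR$ \cite[Lemma 1.1.3]{Katz}. The crystal is then evaluated on the rings $R/p^iR$, in which $p$ generates an ideal with nilpotent divided powers.

\section{Proof of a lower bound for the transcendence degree}\label{lower}

This section relies on two theorems of Philippon. The first is a special case of his zero estimate \cite[Th\'eor\`eme 2.1]{PhilipponZero}.

\begin{theorem}[Philippon]\label{zero}
Let $G$ be a connected commutative algebraic group of dimension $d$ over $\C_p$, embedded in a projective space. Let $W\subset\Lie G$ be a subspace and $\Lambda\subset G(\C_p)$ a finite subgroup. Suppose that a homogeneous polynomial of degree $D$, not identically zero on $G$, vanishes to order greater than $dS$ along $W$ at every point of $\Lambda$. Then there is a connected algebraic subgroup $H\ne G$ such that
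\[
\binom{S+\ell}{\ell}\cdot\#\big((\Lambda+H)/H\big)\le c\,D^{\dim G/H}.
\]
Here $\ell$ is the dimension of the image of $W$ in $\Lie(G/H)$, and $c$ depends only on the embedded group.
\end{theorem}

The second is a special case of his criterion \cite[Th\'eor\`eme 2.11]{PhilipponCriterion}, which holds at every place of a number field.

\begin{theorem}[Philippon]\label{criterion}
Let $\theta\in\C_p^q$, let $t\ge0$ be an integer, and let $\kappa>t+1$. Suppose that for every large integer $L$ there is a family of polynomials in $\cO_k[X_1,\ldots,X_q]$, each of size at most $L(\log L)^3$ and satisfying $|P(\theta)|\le\exp(-L^{\kappa})$, with no common zero $\theta'$ in the ball $|\theta'-\theta|\le\exp(-L^{\kappa})$. Then $\Q(\theta)$ has transcendence degree greater than $t$.
\end{theorem}

Our aim is the following bound.

\begin{proposition}\label{bound}
Let $A$ and $B$ be simple, non-isogenous abelian varieties of dimension $g$ over $\Qb$ with good reduction, and let $f\colon A_0\to B_0$ be an isogeny. Suppose that $f_*$ maps a hyperplane of $V_A$ into $V_B\otimes\Qb_p$. Then the entries of the matrix of $f_*$ in bases defined over $\Qb$ generate a field of transcendence degree at least $g$.
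\end{proposition}

We begin with the construction. Put $Y=A\times B$ and $G=A^{\natural}\times B^{\natural}$, and let $\pi\colon G\to Y$ be the projection. Fix a symmetric very ample line bundle $\cL$ on $Y$ and a nonzero section $s$ of $\cL$. Let $k$ be a number field over which these are defined and over which $Y$ has good reduction at our place. Extend $\cL$ to the abelian scheme over the local ring of $k$ at that place, and let $e$ be a local generator of $\cL$ at the origin of the special fiber. Choose bases $E_1,\ldots,E_{2g}$ of $\Lie A^{\natural}$ and $E'_1,\ldots,E'_{2g}$ of $\Lie B^{\natural}$ over the same local ring, and regard them as invariant vector fields on $G$. From now on $L$ is a large integer, and implied constants do not depend on $L$.

The fibers of $\pi$ are affine spaces, so a section of $\pi^*\cL$ has a degree along the fibers, which we call its \emph{vertical degree}. The connections on $\cL$ form a torsor under $\Omega^1_Y$. Its class is the nondegenerate tensor $c_1(\cL)\in H^1(Y,\cO_Y)\otimes H^0(Y,\Omega^1_Y)$, so it is isomorphic to $G$ as an affine bundle over $Y$. Thus $\pi^*\cL$ has a tautological connection. Along invariant vector fields $D_1,\ldots,D_{2g}$ lifting a basis of $\Lie Y$, this connection is given locally by
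\[
\nabla_i(he)=(D_ih-u_ih)\,e,
\]
where $u_1,\ldots,u_{2g}$ are affine coordinates on the fibers. For a multi-index $\beta$ with $|\beta|=\beta_1+\cdots+\beta_{2g}\le L$, put
\[
s_{\beta}=\nabla_1^{\beta_1}\cdots\nabla_{2g}^{\beta_{2g}}\,\pi^*s .
\]
Invariant vector fields do not raise the vertical degree, so $s_{\beta}$ has leading form $\pm u^{\beta}s$. The $s_\beta$ are therefore linearly independent global sections of $\pi^*\cL$ of vertical degree at most $L$. Their number is
\[
m=\binom{L+2g}{2g}\gg L^{2g}.
\]

For a $2g\times2g$ matrix $X$, put $E_i(X)=E_i+\sum_jX_{ij}E'_j$, and let $W_X\subset\Lie G$ be the span of the $E_i(X)$.

\begin{lemma}\label{order}
There is an integer $c_1$ with the following property. If $X\in{\rm GL}_{2g}(\C_p)$, then no nonzero section of $\pi^*\cL$ over $\C_p$ of vertical degree at most $L$ vanishes at the origin to order greater than $c_1L$ along $W_X$.
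\end{lemma}

\begin{proof}
Compactify $G$ as a projective bundle over $Y$, with divisor $E_\infty$ at infinity. Fix a projectively normal embedding by a line bundle $\pi^*\cL^a\otimes\cO(bE_\infty)$ with $a,b\ge1$.

Suppose that $h\neq0$ has vertical degree at most $L$ and vanishes at the origin to order greater than $4gS$ along $W_X$. Put $\nu=\lceil\sqrt L\,\rceil$. Then $[\nu]^*h$ is a section of $\pi^*\cL^{\nu^2}\otimes\cO(LE_\infty)$, and it vanishes to the same order at every $\nu$-torsion point. Multiplying it by a nonzero section of $\pi^*\cL^{(a-1)\nu^2}\otimes\cO((b\nu^2-L)E_\infty)$, we obtain a homogeneous polynomial of degree $\nu^2$.

Apply Theorem \ref{zero} with $\Lambda=G[\nu]$. The quotient $G/H$ is an extension of an abelian variety of dimension $g'$ by a vector group of dimension $v'$, and the image of $\Lambda$ in it has $\nu^{2g'}$ elements. Hence
\begin{equation}\label{zeroineq}
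S^{\ell}\ll\nu^{2v'}\ll L^{v'},
\end{equation}
uniformly in $X$. It remains to check that $\ell\ge\max(1,v')$.

Since $A$ and $B$ are simple and not isogenous, $\pi(H)$ is one of $0$, $A\times0$, $0\times B$ and $Y$. If $\pi(H)$ contains $A\times0$, then $A^{\natural}$ maps into the vector part of $G/H$, so $H$ contains $A^{\natural}\times0$. The same holds for $B$, and this excludes $\pi(H)=Y$. If $\pi(H)$ is one factor, then $G/H$ is a quotient of the universal extension of the other. As $X$ is invertible, $W_X$ then maps onto $\Lie(G/H)$, and $\ell=g+v'$. Finally, if $\pi(H)=0$, then $\dim H=2g-v'$, so $\ell\ge v'$. In this case we also have $\ell\ge g$, because $W_X$ maps onto $\Lie A$. Thus \eqref{zeroineq} gives $S\ll L$.
\end{proof}

For a fixed positive integer $d$, consider the matrix with $m$ columns
\begin{equation}\label{matrix}
\cQ(X)=\Big(d^{L}\cdot E_1(X)^{\alpha_1}\cdots E_{2g}(X)^{\alpha_{2g}}(s_{\beta}/e)(0)\Big)_{|\alpha|\le c_1L,\ |\beta|\le L}.
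\end{equation}
By Lemma \ref{order}, it has rank $m$ whenever $X$ is invertible.

Each coefficient of an entry is obtained by applying $O(L)$ first order operators, taken from a fixed finite list, to the function $s/e$. Write functions near the origin as polynomials in fixed affine coordinates. One operator raises the degree by $O(1)$, multiplies the length by $O(L)$, and introduces a fixed denominator. For a suitable $d$, the entries of $\cQ$ therefore lie in $\cO_k[X]$ and have size $O(L\log L)$. A fixed power of $p$ times $\nabla_i$ preserves integral sections on the model of $G$ at our place, since that model is of finite type. After enlarging $d$, we may thus also assume that every $d^Ls_\beta$ is an integral section.

We are free to replace $f$ by a positive integer multiple. We may therefore assume that $\psi$ exists as in Theorem \ref{messing}, and that the matrix $\theta$ defined by $f_*E_i=\sum_j\theta_{ij}E'_j$ has entries in $pR$. Put
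\[
\kappa=g+\tfrac12,\qquad\varepsilon=\exp(-L^{\kappa}).
\]
The next lemma is the main step.

\begin{lemma}\label{lowrank}
For large $L$, the matrix $\cQ(\theta)$ lies within $\varepsilon$ of a matrix of rank at most $m/2$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $R$, let $j=(1,\psi)\colon\widehat A^{\natural}\to\widehat A^{\natural}\times\widehat B^{\natural}$ be the graph of $\psi$, and put
\[
\mathcal H=H^0(\widehat A^{\natural},j^*\pi^*\cL).
\]
On the special fiber $A_0^{\natural}$, the bundle $j^*\pi^*\cL$ is the pullback of the line bundle $M=(1,f)^*\cL$ on $A_0$. The module $\mathcal H$ is torsion free and $\varpi$-adically separated, and $\mathcal H/\varpi\mathcal H$ embeds in the space of sections of this pullback.

Let $\mathcal S$ be the free $R$-module with basis $d^Ls_\beta$. The differential of $j$ sends $E_i$ to $E_i(\theta)$, so $j^*\colon\mathcal S\to\mathcal H$ is injective by Lemma \ref{order}. Since $R$ is complete, the saturation of the image is free of rank $m$. By the theory of elementary divisors, $\mathcal S$ has a basis $h_1,\ldots,h_m$ such that
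\[
j^*h_i=\varpi^{n_i}h_i',
\]
where $n_i\ge0$ and the reductions $\overline{h_i'}$ are linearly independent. We will show that few of the $n_i$ are small.

Choose a basis $\xi_1,\ldots,\xi_g$ of the $R$-module $V_A$ such that $f_*\xi_2,\ldots,f_*\xi_g$ lie in $V_B$, and let $v_1,\ldots,v_g$ be the corresponding coordinates. On the closed unit polydisc we have
\begin{equation}\label{psi}
\psi\Big(\sum_{i=1}^g v_i\xi_i\Big)=\exp(v_1f_*\xi_1)+\sum_{i=2}^g v_if_*\xi_i .
\end{equation}
Indeed, the exponential converges because $f_*\xi_1$ is divisible by $p$, and the two sides are analytic homomorphisms with the same differential.

Let $x$ be a point of $\widehat A^{\natural}$ over a finite unramified extension of $R$. On an affine neighborhood of the reduction of $\pi j(x)$ in the model of $Y$, trivialize both $\cL$ and the affine bundle $G$. There $h_i$ is a polynomial of degree at most $L$ in the fiber coordinates, and its coefficients are integral regular functions. By Taylor's formula, an integral regular function restricts on the curve
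\[
v_1\longmapsto\big(x,\ \psi(x)+\exp(v_1f_*\xi_1)\big)
\]
to a series $\sum_r a_rp^rv_1^r/r!$ with integral $a_r$. Since $p$ is odd, this series lies in the ring $\mathcal R$ of series $\sum_r b_rv_1^r$ with $|b_r|\le p^{-r/2}$.

By \eqref{psi}, the point $j(x+\sum v_i\xi_i)$ is obtained from this curve by a vertical translation which is linear in $v$, with integral coefficients. Hence the restriction of $j^*h_i$ to the fiber through $x$ is a polynomial of degree at most $L$ in $v_1,\ldots,v_g$ with coefficients in $\mathcal R$. In particular, it has degree at most $L$ in each of $v_2,\ldots,v_g$, and its terms of degree $r$ in $v_1$ have absolute value at most $p^{-(r-L)/2}$. Now divide by $\varpi^{n_i}$ and reduce. The chosen generator of $\cL$ becomes constant along the fiber. It follows that on every fiber of $A_0^{\natural}\to A_0$, the section $\overline{h'_i}$ involves only monomials $v^{\mu}$ with
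\begin{equation}\label{monomials}
\mu_1\le L+2n_i,\qquad\mu_2,\ldots,\mu_g\le L .
\end{equation}

Order the monomials by degree and then lexicographically. The leading coefficient of a section of the pullback of $M$ does not depend on the choice of origin in the fibers, so it is a global section of $M$. A space of sections which involves at most $J$ monomials therefore has dimension at most $J\cdot h^0(A_0,M)$. By \eqref{monomials}, for every $n\geq 0$,
\begin{equation}\label{count}
\#\{i:n_i\le n\}\le h^0(A_0,M)\,(L+1)^{g-1}(L+2n+1).
\end{equation}
Choose $n\ll L^{\kappa}$ with $|\varpi|^n\le\varepsilon$. The right side of \eqref{count} is then $O(L^{2g-1/2})$, which is at most $m/2$ for large $L$.

Finally, the $E_i$ are integral vector fields, and $j^*e$ is a local generator at the origin. Therefore
\[
\big|E(\theta)^{\alpha}(h_i/e)(0)\big|=\big|E^{\alpha}(j^*h_i/j^*e)(0)\big|\le|\varpi|^{n_i}
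\]
for all $\alpha$. After a change of basis in ${\rm GL}_m(R)$, all but at most $m/2$ columns of $\cQ(\theta)$ thus have norm at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
For large $L$, let $\mathcal P_L$ be the finite set of all $P\in\cO_k[X]$ of size at most $L(\log L)^3$ with $|P(\theta)|\le\varepsilon$. Let $|\theta'-\theta|\le\varepsilon$. Then $\theta'$ is integral and invertible, so $\cQ(\theta')$ has rank $m$. We also have $|\cQ(\theta')-\cQ(\theta)|\le\varepsilon$. By Lemma \ref{lowrank}, we may apply Lemma \ref{counting} at $\theta'$ with $\delta\ll L\log L$. We obtain $P$ of size $O(L(\log L)^2)$ with $0<|P(\theta')|\le\varepsilon$. Then $|P(\theta)|\le\varepsilon$ as well, so $P\in\mathcal P_L$.

Hence $\mathcal P_L$ has no common zero in the ball of radius $\varepsilon$ about $\theta$. Theorem \ref{criterion} with $t=g-1$ completes the proof.
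\end{proof}

\section{Proof of the Rohrlich--Lang conjecture for denominator $p^n$}\label{proofmain}

Let $N=p^n$, $K=\Q(\zeta_N)$ and $g=\varphi(N)/2$. By Section \ref{diamond} we may assume that $g\ge4$. Let $\mathcal F$ be the algebraic closure in $\Qb_p$ of the field generated by the $g$ numbers of Theorem \ref{main}. We must show that $\mathcal F$ has transcendence degree at least $g$.

For a CM type $\Phi\subset\Hom(K,\Qb)$, there is an abelian variety $A_\Phi$ over $\Qb$ with CM by $\cO_K$ of type $\Phi$. It is unique up to $K$-linear isogeny, and it has good reduction. The space $H^1_{\rm dR}(A_\Phi)$ has a basis $\omega_\sigma$, indexed by $\Hom(K,\Qb)$, such that $K$ acts on $\omega_\sigma$ through $\sigma$. The class $\omega_\sigma$ is holomorphic exactly when $\sigma\in\Phi$.

Since $p$ is totally ramified in $K$, we can fix $\tau\in{\rm Gal}(\Qb_p/\Q_p^{\rm nr})$ with $\tau(\zeta_N)=\zeta_N^{-1}$. Let $[\tau]$ be the semilinear operator on de Rham cohomology which corresponds to $1\otimes\tau$ under \eqref{BO}. It commutes with all homomorphisms of reductions, and in particular with $K$. Therefore
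\[
[\tau]\,\omega_\sigma=u_\sigma(\Phi)\,\omega_{\bar\sigma}
\]
for a number $u_\sigma(\Phi)\in\Qb_p^{\times}$, which is well defined up to $\sim$.

We need two known results on the operator $[\tau]$. The first is Coleman's formula \cite[Theorem 3.13]{Coleman} in the form given by Kashio \cite{Kashio}. We state only the case that we use, and only up to algebraic factors.

\begin{theorem}[Coleman]\label{coleman}
For $0<a<N$ with $p\nmid a$, let $\eta_a$ be the class of $x^{a-1}y^{a-N}dx$ on the Fermat curve $x^N+y^N=1$. Put $\mathrm B(z)=\GD(z)^2/\GD(2z)$. Then
\[
[\tau]\,\eta_a\in\Qb^{\times}\cdot\frac{\mathrm B(a/N)}{\mathrm B(1-a/N)}\,\eta_{N-a}.
\]
\end{theorem}

\begin{theorem}[Deligne \cite{Deligne}; Blasius and Wintenberger \cite{Blasius}]\label{hodge}
Let $A$ be an abelian variety over $\Qb$ with good reduction. The de Rham component of a Hodge class in $H^{2w}(A(\C),\Q(w))$ is defined over $\Qb$ and lies in $H^{2w}_{\rm cris}(A_0)$. In particular, it is fixed by $[\tau]$.
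\end{theorem}

The next argument is the crystalline form of the usual reduction of CM periods to gamma values; compare \cite{Deligne, Kashio}.

\begin{lemma}\label{ugamma}
For every CM type $\Phi$ of $K$ and every $\sigma$, we have $u_\sigma(\Phi)\in\mathcal F$.
\end{lemma}

\begin{proof}
Suppose first that each embedding of $K$ lies in exactly $w$ of the types $\Phi_1,\ldots,\Phi_{2w}$. The tensor product over $K$ of the spaces $H^1(A_{\Phi_i}(\C),\Q)$ is then a space of Hodge classes on $\prod_iA_{\Phi_i}$, and its complexification is spanned by the classes $\omega_\sigma\otimes\cdots\otimes\omega_\sigma$. By Theorem \ref{hodge}, the $\Qb$-span of the latter classes has a basis fixed by $[\tau]$. This span is therefore stable under $[\tau]$, and $\prod_iu_\sigma(\Phi_i)\sim1$. In particular, $u_\sigma(\overline\Phi)\sim u_\sigma(\Phi)^{-1}$. Replacing a type by its conjugate whenever its coefficient is negative, we obtain for arbitrary integers $r_i$
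\begin{equation}\label{monomial}
\sum_ir_i\left(\mathbf 1_{\Phi_i}-\tfrac12\right)=0\qquad\Longrightarrow\qquad\prod_iu_\sigma(\Phi_i)^{r_i}\sim1 .
\end{equation}

The classes $\eta_a$ come from the hyperelliptic quotient $y^2=1-4x^N$ of the Fermat curve. They form an eigenbasis for the part of its Jacobian on which $\Z[\zeta_N]$ acts, and this part has type $\Psi=\{\zeta_N\mapsto\zeta_N^a:0<a<N/2\}$. By Theorem \ref{coleman} and \eqref{relations}, every $u_\sigma(\Psi)$ lies in $\mathcal F$. Composing the action of $K$ with an automorphism of $K$ only permutes the eigenlines, so the same holds for all translates of $\Psi$.

For every odd character $\chi$ modulo $N$,
\[
\sum_{0<a<N/2}\chi(a)=\big(2-\overline\chi(2)\big)L(0,\chi)\ne0,
\]
where no Euler factor vanishes because the conductor of $\chi$ is a positive power of $p$. Hence the translates of $\mathbf 1_\Psi-\frac12$ span all odd $\Q$-valued functions on $(\Z/N\Z)^{\times}$. The lemma now follows from \eqref{monomial}.
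\end{proof}

\begin{lemma}\label{isogeny}
Let $A=A_\Phi$ and $B=A_{\Phi'}$ for two CM types of $K$. There is a $K$-linear isogeny $f\colon A_0\to B_0$, and the numbers $c_\sigma$ defined by $f^*\omega^B_\sigma=c_\sigma\omega^A_\sigma$ lie in $\mathcal F$.
\end{lemma}

\begin{proof}
Over a large finite field with $q$ elements, the Frobenius endomorphisms of $A_0$ and $B_0$ are elements of $\cO_K$ whose complex absolute values all equal $\sqrt q$. There is only one prime of $K$ above $p$, so their ratio is a unit, and hence a root of unity. Over a larger field they are equal. By Tate's theorem \cite{Tate}, the $K$-linear elements of $\Hom(A_0,B_0)\otimes\Q$ then form a $K$-vector space of dimension one. Let $f$ be an isogeny in it.

Since $f^*$ commutes with $[\tau]$, we have
\begin{equation}\label{commute}
\tau(c_\sigma)\,u_\sigma(\Phi)=u_\sigma(\Phi')\,c_{\bar\sigma}.
\end{equation}

Choose polarizations of $A$ and $B$ whose Rosati involutions induce complex conjugation on $K$. The associated forms on de Rham cohomology are defined over $\Qb$, and they pair $\omega_\sigma$ nontrivially with $\omega_{\bar\sigma}$. The adjoint $f'$ of $f$ is $K$-linear, so $ff'\in K^{\times}$. The identity $\langle f^*x,f^*y\rangle=\langle x,(ff')^*y\rangle$ gives
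\begin{equation}\label{dual}
c_\sigma c_{\bar\sigma}\sim1 .
\end{equation}

Next, $\tau$ acts trivially on the residue field. The conjugates $A^\tau$ and $B^\tau$ therefore again have reductions $A_0$ and $B_0$. Applying \eqref{BO} to these conjugates, we find that $f^*(\omega_\sigma^B)^\tau=\tau(c_\sigma)(\omega_\sigma^A)^\tau$. Their CM types are $\overline\Phi$ and $\overline{\Phi'}$. Hence there are $K$-antilinear isogenies $h_A\colon A\to A^\tau$ and $h_B\colon B\to B^\tau$ over $\Qb$, and each pulls $(\omega_\sigma)^\tau$ back to an algebraic multiple of $\omega_\sigma$. On the reductions, $h_B^{-1}fh_A$ is $K$-linear, so it lies in $K^{\times}f$. Thus $\tau(c_\sigma)\sim c_\sigma$.

Together with \eqref{commute} and \eqref{dual}, this gives
\[
c_\sigma^2\sim u_\sigma(\Phi')/u_\sigma(\Phi),
\]
and Lemma \ref{ugamma} shows that $c_\sigma\in\mathcal F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
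Use a generator of the cyclic group $(\Z/N\Z)^{\times}$ to identify $\Hom(K,\Qb)$ with $\Z/2g\Z$. Complex conjugation becomes addition of $g$. Consider the CM types
\[
\Phi=\{0,1,2,\ldots,g-1\},\qquad\Phi'=\{0\}\cup\{2,\ldots,g-1\}\cup\{g+1\}.
\]
The first is one run of consecutive residues. The second consists of three runs, of lengths $1$, $g-2$ and $1$. Since $g\ge4$, neither type is fixed by a nonzero translation, and they are not translates of each other. Hence $A=A_\Phi$ and $B=A_{\Phi'}$ are simple and not isogenous.

Let $f$ be as in Lemma \ref{isogeny}. In the bases $e_\sigma$ dual to the $\omega_\sigma$, the map $f_*$ is diagonal with entries $c_\sigma$. The space $V_A$ is spanned by the $e^A_\sigma$ with $\sigma\notin\Phi$, and $V_B$ by the $e^B_\sigma$ with $\sigma\notin\Phi'$. There are $g-1$ embeddings outside $\Phi\cup\Phi'$, so $f_*$ maps a hyperplane of $V_A$ into $V_B\otimes\Qb_p$.

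By Proposition \ref{bound}, the $c_\sigma$ generate a field of transcendence degree at least $g$. By Lemma \ref{isogeny}, this field lies in $\mathcal F$. Since $\mathcal F$ is algebraic over the field generated by the $g$ numbers $\GD(a/N)$, these numbers are algebraically independent.
\end{proof}

\section{Proof of the applications to hypergeometric sums and $L$-functions}\label{proofsums}

Here we need the case
\begin{equation}\label{gauss}
\sum_{k=0}^{\infty}\frac{(\frac12)_k^2}{k!\,(x+1)_k}=\frac{\Gamma(x+1)\Gamma(x)}{\Gamma(x+\frac12)^2},\qquad x>0,
\end{equation}
of Gauss's summation theorem \cite[Theorem 2.2.2]{AAR}.

\begin{proof}[Proof of Theorem \ref{sums}]
Let $F(x)$ denote the series in \eqref{gauss}. We have $(\frac12)_k^2/k!\in\Z_p$ and $1/(x+1)_k\in x^{-k}\Z[[x^{-1}]]$. Thus $F$ defines an element of $1+x^{-1}\Z_p[[x^{-1}]]$ with rational coefficients. For $|x|>1$ the original series converges $p$-adically to the value of this power series.

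The same power series is the asymptotic expansion of the real factorial series $F(x)$ as $x\to+\infty$. By \eqref{gauss} and Stirling's expansion, its formal logarithm is the expansion in $x^{-1}$ of $G_p(x+1)+G_p(x)-2G_p(x+\frac12)$ obtained from \eqref{stirling}. Both expansions converge for $|x|>1$, so
\[
\log_pF(x)=G_p(x+1)+G_p(x)-2G_p\left(x+\tfrac12\right),\qquad x\in\Q_p\setminus\Z_p .
\]
By \eqref{relations} with $m=2$, we obtain
\[
F\left(\frac aN\right)\sim\frac{\GD(a/N)^4}{\GD(2a/N)^2}.
\]
Up to algebraic factors, the sums are therefore Laurent monomials in the numbers of Theorem \ref{main}. The matrix of exponents is $4I-2P$, where $P$ is a signed permutation matrix. This matrix is nonsingular, so the sums are algebraically independent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lcor}]
Let $N$ be the conductor of $\chi$. Since $\log_pN=0$, the formula for the derivative at zero \cite[\S11.5]{Cohen} reads
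\[
L_p'(0,\chi\omega)=\sum_{0<a<N}\chi(a)\,G_p\left(\frac aN\right).
\]
By (R), the sum over the conjugates of $\chi$ is the logarithm of the product of the numbers $\GD(a/N)^{2t(a)}$, over $0<a<N/2$ with $p\nmid a$, where $t(a)=\sum_{\chi'}\chi'(a)\in\Z$. As $t(1)\ne0$, this product is transcendental by Theorem \ref{main}. The kernel of $\log_p$ consists of algebraic numbers, and the corollary follows.
\end{proof}

\section{Conjectures}\label{conjectures}

For other denominators there can be further relations. The logarithm of Morita's gamma function is a finite sum of values of $G_p$, so the Gross--Koblitz formula also constrains $\GD$. We expect it to be the only additional source of relations, which leads to the following count.

\begin{conjecture}
Let $N=p^nm$ with $n\ge1$ and $p\nmid m$. Let $r$ be the number of odd characters $\chi$ modulo $m$ with $\chi(p)=1$. Then the numbers $\GD(x)$ with $x\in\frac1N\Z\setminus\Z_p$ generate a field of transcendence degree $\varphi(N)/2-r$.
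\end{conjecture}

Theorem \ref{main} is the case $m=1$. When $-1$ is not a power of $p$ modulo $m$, two CM types which differ in one place do not have $K$-linearly isogenous reductions. The argument above does not apply in that case.

\begin{thebibliography}{99}

\bibitem{AnconaFratila}
G. Ancona and D. Fr\u{a}\c{t}il\u{a}.
\newblock Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods.
\newblock arXiv:2207.09213.

\bibitem{ABP}
G. W. Anderson, W. D. Brownawell, and M. A. Papanikolas.
\newblock Determination of the algebraic relations among special $\Gamma$-values in positive characteristic.
\newblock {\em Ann. of Math. (2)}, 160:237--313, 2004.

\bibitem{Andre}
Y. Andr\'e.
\newblock {\em Period mappings and differential equations. From $\C$ to $\C_p$}, volume 12 of {\em MSJ Memoirs}.
\newblock Mathematical Society of Japan, 2003.

\bibitem{AAR}
G. E. Andrews, R. Askey, and R. Roy.
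\newblock {\em Special functions}.
\newblock Cambridge University Press, 1999.

\bibitem{BerthelotOgus}
P. Berthelot and A. Ogus.
\newblock $F$-isocrystals and de Rham cohomology. I.
\newblock {\em Invent. Math.}, 72:159--199, 1983.

\bibitem{Beukers}
F. Beukers.
\newblock Irrationality of some $p$-adic $L$-values.
\newblock {\em Acta Math. Sin. (Engl. Ser.)}, 24:663--686, 2008.

\bibitem{Blasius}
D. Blasius.
\newblock A $p$-adic property of Hodge classes on abelian varieties.
\newblock In {\em Motives}, Proc. Sympos. Pure Math. 55, Part 2, pages 293--308. Amer. Math. Soc., 1994.

\bibitem{Calegari}
F. Calegari.
\newblock Irrationality of certain $p$-adic periods for small $p$.
\newblock {\em Int. Math. Res. Not.}, 2005(20):1235--1249, 2005.

\bibitem{ChatterjeeGun}
T. Chatterjee and S. Gun.
\newblock The digamma function, Euler--Lehmer constants and their $p$-adic counterparts.
\newblock {\em Acta Arith.}, 162:197--208, 2014.

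\bibitem{Chudnovsky}
G. V. Chudnovsky.
\newblock {\em Contributions to the theory of transcendental numbers}.
\newblock Amer. Math. Soc., 1984.

\bibitem{Cohen}
H. Cohen.
\newblock {\em Number theory. Vol. II}, volume 240 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 2007.

\bibitem{Coleman}
R. F. Coleman.
\newblock On the Frobenius matrices of Fermat curves.
\newblock In {\em $p$-adic analysis (Trento, 1989)}, Lecture Notes in Math. 1454, pages 173--193. Springer, 1990.

\bibitem{Deligne}
P. Deligne.
\newblock Hodge cycles on abelian varieties.
\newblock In {\em Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, pages 9--100. Springer, 1982.

\bibitem{Diamond}
J. Diamond.
\newblock The $p$-adic log gamma function and $p$-adic Euler constants.
\newblock {\em Trans. Amer. Math. Soc.}, 233:321--337, 1977.

\bibitem{GrossKoblitz}
B. H. Gross and N. Koblitz.
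\newblock Gauss sums and the $p$-adic $\Gamma$-function.
\newblock {\em Ann. of Math. (2)}, 109:569--581, 1979.

\bibitem{Kashio}
T. Kashio.
\newblock Fermat curves and a refinement of the reciprocity law on cyclotomic units.
\newblock {\em J. Reine Angew. Math.}, 741:255--273, 2018.

\bibitem{Katz}
N. Katz.
\newblock Serre--Tate local moduli.
\newblock In {\em Surfaces alg\'ebriques}, Lecture Notes in Math. 868, pages 138--202. Springer, 1981.

\bibitem{Lang}
S. Lang.
\newblock Relations de distributions et exemples classiques.
\newblock {\em S\'eminaire Delange--Pisot--Poitou}, 19, Exp. 40, 1977/78.

\bibitem{LaurentRoy}
M. Laurent and D. Roy.
\newblock Criteria of algebraic independence with multiplicities and interpolation determinants.
\newblock {\em Trans. Amer. Math. Soc.}, 351:1845--1870, 1999.

\bibitem{MazurMessing}
B. Mazur and W. Messing.
\newblock {\em Universal extensions and one dimensional crystalline cohomology}.
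\newblock Lecture Notes in Math. 370. Springer, 1974.

\bibitem{Messing}
W. Messing.
\newblock {\em The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}.
\newblock Lecture Notes in Math. 264. Springer, 1972.

\bibitem{PhilipponCriterion}
P. Philippon.
\newblock Crit\`eres pour l'ind\'ependance alg\'ebrique.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 64:5--52, 1986.

\bibitem{PhilipponZero}
P. Philippon.
\newblock Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
\newblock {\em Bull. Soc. Math. France}, 114:355--383, 1986. Errata, 115:397--398, 1987.

\bibitem{Tate}
J. Tate.
\newblock Endomorphisms of abelian varieties over finite fields.
\newblock {\em Invent. Math.}, 2:134--144, 1966.

\bibitem{Wei}
F.-T. Wei.
\newblock $v$-adic Chowla--Selberg formula over function fields.
\newblock arXiv:2609.23287.

\bibitem{Xiang}
Li Xiang.
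\newblock Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values.
\newblock arXiv:2612.21001.

\bibitem{YuanZhang}
X. Yuan and S.-W. Zhang.
\newblock On the averaged Colmez conjecture.
\newblock {\em Ann. of Math. (2)}, 187:533--638, 2018.

\end{thebibliography}

\end{document}
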